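# Transitive cylindric billiards are Bernoulli: the Erdőtarcsa conjecture and hard balls in a box

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Erdőtarcsa conjecture of Simányi and Szász: a cylindric billiard is ergodic if and only if it is transitive, and it is then a completely hyperbolic Bernoulli flow. The cylinders may intersect or touch, and their bases need not be round. It follows that any number of hard balls of equal radius in a rectangular box form a Bernoulli system when the configuration space is connected.

## 1. Results

Let $\mathcal L\subset\mathbb R^d$ be a lattice, $d\ge2$. A *cylinder* is a set $C=\Omega+A$ with the following properties.

- $A$ is a subspace spanned by lattice vectors, and the *base space* $L=A^\perp$ has dimension at least 2.
- $\Omega\subset L$ is bounded, open and convex. Its boundary is real analytic and semialgebraic, with positive definite second fundamental form.

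The classical case is that of round balls $\Omega$.

Take finitely many cylinders and all their lattice translates. A *table* $Q$ is a connected component of the complement of their closures in $\mathbb R^d/\mathcal L$. The billiard flow $S^t$ preserves the Liouville probability measure $\mu$ on $M=Q\times\mathbb S^{d-1}$.

The *corner set* $\Gamma$ consists of the points on the boundaries of two distinct cylinders. It has dimension at most $d-2$. A cylinder is a *wall* if its boundary, modulo $\mathcal L$, meets $\partial Q\setminus\Gamma$. Since $\Gamma$ disconnects no open set, the other cylinders can be deleted without changing $Q$. We always delete them, as any formulation of the conjecture must.

Let $L_1,\dots,L_k$ be the distinct base spaces of the walls. The table is *transitive* if there is no nontrivial orthogonal splitting of $\mathbb R^d$ such that each $L_i$ lies in one of the two summands.

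**Theorem.** *The billiard flow in $Q$ is ergodic if and only if $Q$ is transitive. In that case it is completely hyperbolic and Bernoulli.*

For a component of a hard ball configuration space, the *collision graph* joins two balls if they can be brought into contact within that component, with no other contact occurring.

**Corollary A.** *Consider $N\ge2$ balls of equal radius and arbitrary masses in a rectangular box in $\mathbb R^\nu$, $\nu\ge2$, with reflecting sides. At fixed positive energy, the flow is Bernoulli over every component of the configuration space whose collision graph is connected. In particular, it is Bernoulli if the configuration space is connected.*

**Corollary B.** *Consider $N\ge2$ balls of arbitrary radii and masses on any flat torus of dimension at least 2. Fix the energy, set the momentum to zero, and factor out common translations. The flow is then Bernoulli over every component of the configuration space.*

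### Previous results

The conjecture was posed in [SS]. The best earlier results I know are these.

- Ergodicity holds for dispersing billiards [SC] and for transitive systems of orthogonal cylinders [Sz].
- Simányi [S3] proved the conjecture when $L_i\cap L_j\ne\{0\}$ for all $i,j$, assuming connected interior and positive spatial angles at the boundary.
- Simányi [S2] proved complete hyperbolicity, without ergodicity, under a condition stronger than transitivity, called transverseness.
- Simányi [S4, S5] proved ergodicity for hard balls of equal radius on the standard torus.
- In a box, ergodicity was known for $N=2$ [S1]. For general $N$ and a connected collision graph, Smirnov [Sm] recently excluded additional first integrals polynomial in the momenta.

The theorem removes the intersection and angle hypotheses of [S3] and the transverseness hypothesis of [S2].

### Method

We do not verify the Chernov–Sinai Ansatz. We prove a weaker property: almost everywhere on a hypersurface, neutral vectors are tangent to it (Proposition 6). This already implies the tail bound that the Ansatz is used for (Proposition 9). A Baire category argument then removes the remaining obstacles to ergodicity.

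Several ideas are borrowed. Proposition 10 and Lemma 11 follow the scheme of the fundamental theorem [SC, KSS], with algebraicity used as in [BCST]. The sign argument in Lemma 1 appears in [S3], as does the tangency of neutral vectors to non-sufficiency manifolds. Lemma 5 builds on [SS, S2]. Step 2 of §6 adapts [S4].

## 2. Preliminaries

Points of $M$ are called *states*. Local arguments take place in a fixed component $\tilde Q$ of the preimage of $Q$ in $\mathbb R^d$. A cylinder with base space $L_i$ has *type* $i$. Let $P_i$ be the orthogonal projection onto $L_i$, and let $G_i=SO(L_i)$ act trivially on $L_i^\perp$. We also use $\mu$ for outer measure. Every statement about futures has a time-reversed version.

A collision is *singular* if it is tangential or occurs in $\Gamma$. An orbit segment without singular collisions is *regular*. Bounded regular segments with a given list of collisions depend analytically and semialgebraically on the initial state. A set is *exceptional* if it is covered by countably many semialgebraic sets with empty interior.

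We use standard semialgebraic geometry. In particular, let $X$ be a compact subset of a semialgebraic set of codimension $m$, and let $|X|$ be its Hausdorff measure in that codimension. Then its $r$-neighbourhood has volume $(\mathrm{const}\cdot|X|+o(1))r^m$.

### Jacobi fields

A variation of a regular trajectory is a constant multiple of the velocity plus a *Jacobi field* $Y\perp v$. We identify $Y$ with the tangent vector $(Y,\dot Y)$, and identify vectors at different times by the reflections. Then $Y$ is continuous and piecewise linear. At a collision of type $i$, the derivative $\dot Y$ jumps by $\Theta Y$, where $\Theta$ is symmetric and positive semidefinite, and

$$\Theta\xi=0\iff P_i\xi\in\mathbb R P_iv$$

(see [S3, (3.7)]). Consequently:

- $|Y|$ is convex;
- $\omega(w,Y)=\langle w,\dot Y\rangle-\langle\dot w,Y\rangle$ is constant for any two Jacobi fields;
- along a segment, $\langle Y,\dot Y\rangle$ increases by $\int|\dot Y|^2+\sum\langle\Theta Y,Y\rangle$.

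Call $Y$ *decreasing* if $|Y|$ is nonincreasing. If $Y$ is decreasing during a free flight $[0,\tau]$, then

$$|\dot Y(0)|\le |Y(0)|/\tau. \tag{1}$$

A vector $\xi\in\mathbb R^d$ is *neutral* for a segment if $P_i\xi\in\mathbb RP_iv$ at each of its collisions. If $\langle Y,\dot Y\rangle$ vanishes at both ends of a segment, then $Y$ is constant and neutral.

At each collision a neutral vector is a multiple of $v$ plus a vector parallel to the generators of the cylinder. Therefore **a small neutral translation of the initial position changes none of the velocities or collision normals of the segment.**

Let $N^+(x)$ be the neutral space of the whole future of $x=(q,v)$. It equals the neutral space of some finite initial segment. The future is *sufficient* if $N^+(x)=\mathbb Rv$.

### Results quoted

**(Q1)** A trajectory has finitely many collisions in finite time [V, G]. No angle condition is needed; see also [BI, Theorem 1].

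**(Q2)** For a transitive family of base spaces, the groups $G_i$ generate a group acting transitively on the unit sphere [SS].

**(Q3)** Suppose almost every state has a sufficient future. Then the flow is completely hyperbolic, and Pesin theory applies [W, SC, KS]. Up to a null set, $M$ is a countable union of compact blocks whose points have local stable discs of dimension $d-1$ and uniform size. These discs consist of states with regular future. Their tangent vectors are contracted to zero, and they form absolutely continuous families.

Write $W^s(x)$ for the $d$-dimensional global weak stable manifold, obtained by flowing the discs along regular segments. Define $W^u(x)$ likewise. We use Hopf's argument in its usual form. If $f$ is an invariant indicator function, then for $x,y$ outside a null set,

$$W^s(x)\text{ and }W^u(y)\text{ meet transversally somewhere}\ \Longrightarrow\ f(x)=f(y). \tag{2}$$

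Indeed, by absolute continuity $f$ takes the value $f(x)$ on a subset of positive measure in $W^u(y)$, while $f=f(y)$ almost everywhere on $W^u(y)$.

**(Q4)** An ergodic, completely hyperbolic semi-dispersing billiard flow is a K-flow, and hence Bernoulli [SC, CH, OW]. See also [S2, §1] and [S4, Remark 1.3].

The Katok–Strelcyn hypotheses behind (Q3) and (Q4) hold for all our tables. Add the faces of a fundamental domain as transparent walls. The return map and the bounded return time are then semialgebraic. Łojasiewicz's inequality and the volume estimate above give the required polynomial bounds near singularities.

### Hypersurfaces

A *hypersurface* always means an analytic semialgebraic hypersurface $J\subset M$ tangent to the flow. At each of its points there is a nonzero Jacobi field $w$, unique up to scale, such that $Y$ is tangent to $J$ exactly when $\omega(w,Y)=0$. We call $w$ the *conormal*.

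**Lemma 1.** *The states with singular future form an exceptional set. Apart from countably many sets of codimension at least 2, it is covered by countably many hypersurfaces whose conormals are decreasing up to the singular collision and satisfy $\langle w,\dot w\rangle<0$.*

*Consequently, if $\langle w,\dot w\rangle\ge0$ on a hypersurface $J$, then almost every state of $J$ has a regular future.*

*Proof.* By (Q1), consider the last line before the first singular collision, which occurs at a time $u$. Outside a family of codimension at least 2, this line has a nondegenerate tangency with a wall, or meets a $(d-2)$-dimensional stratum of $\Gamma$ without being tangent to it.

Both conditions define hypersurfaces, with linearized equation $\langle z,Y(u)\rangle=0$. Here $z\perp v$ is a nonzero normal to the wall or the stratum. Thus $w(u)=0$, and convexity of $|w|$ gives the first assertion. A hypersurface with $\langle w,\dot w\rangle\ge0$ is transversal to all these hypersurfaces. ∎

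## 3. Subsystems

If $Q$ is not transitive, the kinetic energy in one summand of the splitting is a nonconstant first integral. We prove the converse by induction on $d$.

From now on $Q$ is transitive, and the theorem is assumed in smaller dimensions. For $d=2$ this assumption is empty. Everything proved below then also holds for transitive tables of smaller dimension.

Let $I$ be a set of types, possibly empty. Join $i,i'\in I$ when $L_i\not\perp L_{i'}$. Let $E_1,\dots,E_p$ be the spans of the base spaces in the components of this graph. This gives an orthogonal splitting

$$\mathbb R^d=E_0\oplus E_1\oplus\dots\oplus E_p .$$

Subscripts $0,\dots,p$ on vectors denote components in this splitting. Put

$$N_I(v)=E_0\oplus\mathbb Rv_1\oplus\dots\oplus\mathbb Rv_p.$$

The set $I$ is transitive exactly when $p=1$ and $E_0=0$.

Suppose $I$ is not transitive. The spaces $E_0$ and $E_j^\perp$, $j\ge1$, are intersections of lattice subspaces. Hence the projections of $\mathcal L$ onto $E_0^\perp$ and onto each $E_j$, $j\geq 1$, are lattices. The first has finite index in the sum of the others. Thus

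$$\mathcal L_j=E_j\cap P_{E_0^\perp}\mathcal L$$

is a lattice in $E_j$.

Keep only the cylinders with type in $I$. The component of their complement containing $\tilde Q$ is a product $E_0\times\prod_j\tilde Q_j$. The image $Q_j$ of $\tilde Q_j$ in $E_j/\mathcal L_j$ is a table. Every type in the $j$-th component of the graph still occurs among its walls, so $Q_j$ is transitive. Since $\dim E_j<d$, its flow $(M_j,S_j^t,\mu_j)$ is completely hyperbolic and Bernoulli.

For a state $x=(q,v)$ with $v_1,\dots,v_p\neq0$, put $x_j=(q_j,v_j/|v_j|)\in M_j$. The map $x\mapsto(x_1,\dots,x_p)$ is a submersion.

The *$I$-motion* of $x$ moves linearly in $E_0$ and follows the lifted orbit of $x_j$, at speed $|v_j|$, in $E_j$. Call $x$ *confined to $I$* if its future is regular and contains only types in $I$. In that case its future is its $I$-motion.

We need equidistribution with a null set that does not depend on the speeds.

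**Lemma 2.** *Let $\phi_j$ be bounded measurable functions on $M_j$ that are uniformly Lipschitz along orbits. For almost every $(y_1,\dots,y_p)$, and simultaneously for all $s_j\in\mathbb R$ and $\lambda_j>0$,*

$$\frac1T\int_0^T\prod_j\phi_j(S_j^{s_j+\lambda_jt}y_j)\,dt\longrightarrow\prod_j\int\phi_j\,d\mu_j .$$

*Proof.* By linearity and induction on $p$, assume $\int\phi_1=0$. After an affine change of time, assume $s_1=0$ and $\lambda_1=1$.

Fix $y_2,\dots,y_p$, and restrict the remaining parameters to a compact set. The products of the other factors form a bounded family of functions $\psi(t)$. On $[0,n]$ this family has a $1/n$-net in the supremum norm whose size is polynomial in $n$.

Represent $S_1^1$ as a Bernoulli shift. Approximate $\phi_1(S_1^ty)$ within $\varepsilon$ in $L^1(M_1\times[0,1])$ by its conditional expectation $\Phi(y,t)$ given $t$ and finitely many coordinates of $y$. For fixed $\psi$, the random variables

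$$\int_0^1\Phi(S_1^my,t)\,\psi(m+t)\,dt,\qquad m=0,1,\dots,$$

are bounded, centred and finitely dependent. Apply Hoeffding's inequality along arithmetic progressions. The average of the first $n$ variables exceeds any fixed positive number in modulus with probability $O(e^{-cn})$.

A union bound over the net and the Borel–Cantelli lemma show that these averages almost surely tend to zero, uniformly in $\psi$. By the ergodic theorem, the approximation contributes $O(\varepsilon)$ in the limit, also uniformly in $\psi$. Let $\varepsilon\to0$ and apply Fubini's theorem. ∎

**Lemma 3.** *There are a finite union $H$ of great hyperspheres in $\mathbb S^{d-1}$ and, for each non-transitive $I$, a set $R_I\subset\prod M_j$ of full measure with the following property.*

*Suppose $x=(q,v)$, with $v\notin H$ and $v_1,\dots,v_p\ne0$. Suppose that for some $(y_j)\in R_I$ we have $x_j\in W^s(y_j)$ for every $j$. Then $x$ has a neighbourhood containing no state confined to $I$.*

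*Proof.* Some wall has type outside $I$, and one of its lifts meets $E_0\times\prod\tilde Q_j$. Choose a smooth $\mathcal L$-periodic function $\phi\ge0$, supported in the translates of this open cylinder and positive somewhere in that product. It suffices to show that $\phi$ is positive somewhere along the $I$-motion of $x$, because this persists near $x$.

The $I$-motion is asymptotic to a curve

$$a(t)=q_0+tv_0+\sum_j a_j(s_j+\lambda_jt),$$

where $a_j$ is a lifted trajectory of $y_j$. Write $e(t)=e^{2\pi it}$ and expand

$$\phi=\sum_{\kappa\in\mathcal L^*}\hat\phi(\kappa)\,e(\langle\kappa,\cdot\rangle).$$

The series converges absolutely.

*Terms with $\kappa_0=0$.* These are products of functions on the tori $E_j/\mathcal L_j$. Their sum is the average of $\phi$ in the directions $E_0$. By Lemma 2, its time average along $a(t)$ is a constant $m>0$.

*Terms with $\beta=\langle\kappa_0,v\rangle\ne0$.* We show that these have time average zero. Put

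$$c_j(h,y)=e\Big(\Big\langle\kappa_j,\int_0^h v(S_j^ty)\,dt\Big\rangle\Big),\qquad U_j^hg=c_j(h,\cdot)\,g\circ S_j^h .$$

The operators $U_j^h$ form a strongly continuous unitary group.

This group has no nonzero eigenfrequency. Indeed, if $U_j^hg=e(\alpha h)g$, then $|g|$ is constant by ergodicity. If $\iota$ reverses velocities, then $g\circ\iota$ has eigenfrequency $-\alpha$. Thus $g/(g\circ\iota)$ is an eigenfunction of $S_j^t$ with frequency $2\alpha$, and mixing gives $\alpha=0$.

Apply Lemma 2 to the functions $c_j(h,\cdot)$, first for rational $h$ and then for all $h$ by uniform approximation. The autocorrelation of $e(\langle\kappa,a(t)\rangle)$ at lag $h$ is

$$e(\beta h)\prod_j\langle U_j^{\lambda_jh}1,1\rangle .$$

Its spectral measure has no atom except possibly at $\beta\ne0$. Its Cesàro means therefore tend to zero, and van der Corput's inequality proves the claim.

We have used Lemma 2 countably often; this defines $R_I$. Choose a finite set of frequencies outside which $\sum|\hat\phi(\kappa)|<m$. For each $\kappa$ in this set with $\kappa_0\neq0$, include $\kappa_0^\perp\cap\mathbb S^{d-1}$ in $H$. Do this for every non-transitive $I$. For $v\notin H$, the lower time average of $\phi$ is then positive. ∎

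## 4. Neutral spaces

A connected analytic semialgebraic manifold has an irreducible real Zariski closure of the same dimension. Passing to a nonempty open subset does not change this closure.

**Lemma 4.** *Let $Z^\circ\subset\mathbb S^{d-1}$ be such a manifold, with Zariski closure $Z$.*

(a) *If $P_i\xi\in\mathbb RP_iv$ for all $v\in Z^\circ$ and all $\xi\perp T_vZ^\circ$, then $G_iZ=Z$.*

(b) *If $G_iZ=Z$ for all $i\in I$, then $T_vZ^\circ\supset N_I(v)^\perp$ wherever $v_1,\dots,v_p\ne0$.*

*Proof.* (a) For $A$ in the Lie algebra of $G_i$, we have $\langle\xi,Av\rangle=\langle P_i\xi,AP_iv\rangle=0$. Thus $Z^\circ$ is locally $G_i$-invariant. By analyticity, a polynomial vanishing on $Z^\circ$ vanishes on $G_iZ^\circ$.

(b) By (Q2), $Z$ is invariant under $\prod_{j\ge1}SO(E_j)$. The vector fields of this action are tangent to $Z^\circ$ on the dense subset where $Z^\circ$ is open in $Z$. By continuity they are tangent everywhere. They span $N_I(v)^\perp$. ∎

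Call a regular future *generic* if both of the following hold:

- none of its velocities lies in $H$;
- for each finite block of consecutive collisions, the dimension of its neutral space is constant near the initial state.

The states without a generic future form an exceptional set.

**Lemma 5.** *Suppose $x=(q,v)$ has a generic future, and each type occurring in it occurs infinitely often. If $I$ is the set of these types, then $N^+(x)=N_I(v)$.*

*Proof.* The space $N_I(v)$ is neutral at every collision with type in $I$. The reflection carries it to the corresponding space for the new velocity. Hence $N_I(v)\subset N^+(x)$. If $I$ is empty, we are done.

Let $F_n(a)$ be the velocity after $n$ collisions of the orbit of $(a,v)$. The kernel of $DF_n$ is the neutral space of those collisions. By constancy of $\omega$ and a dimension count, its image is the orthogonal complement of the transported neutral space.

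By genericity, $F_n$ has constant rank near $q$. It maps a small ball onto a manifold $Z_n^\circ$, with Zariski closure $Z_n$.

For large $n$, the next collision does not reduce the neutral space at $x$. By genericity, it does not reduce it at nearby states either. If this collision has type $i$, Lemma 4(a) gives $G_iZ_n=Z_n$. Since $F_{n+1}(a)\in G_iF_n(a)$, we have $Z_{n+1}\subset Z_n$. These varieties are irreducible and have the same dimension, so they are equal.

Thus $Z_n$ is eventually constant, and it is invariant under every $G_i$ with $i\in I$. Lemma 4(b) gives the reverse inclusion. ∎

**Proposition 6.**

(a) *Almost every state has a sufficient future.*

(b) *Let $J$ be a hypersurface. For almost every $x\in J$ with regular future,*

$$N^+(x)\times\{0\}\subset T_xJ .$$

*Proof.* (a) Divide the states with generic future into countably many classes, according to the set $I$ of types occurring infinitely often and a time after which only these occur. If $I$ is not transitive, Lemma 3 and invariance of $\mu$ show that the class is null. If $I$ is transitive, apply Lemma 5.

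(b) Suppose the inclusion fails on a set $E$ of positive measure in $J$.

We first show that almost every state of $E$ has a generic future. Otherwise one of the countably many genericity conditions, involving the first $n$ collisions, fails on a subset of $E$ of positive measure. By semialgebraicity, it fails throughout a neighbourhood in $J$ of some $x\in E$. We may choose $x$ so that the neutral dimensions of all blocks among these $n$ collisions are constant on that neighbourhood.

A neutral vector transversal to $J$ at $x$ then extends to a smooth field on $J$ of vectors neutral for the first $n$ collisions. Translations along this field fill a neighbourhood of $x$ in $M$. They preserve the velocities and the neutral spaces of all these blocks. So the neutral dimensions are locally constant at $x$. The failed condition must therefore be that some velocity lies in $H$, and this now holds on an open subset of $M$. That is impossible, since the flow is a local diffeomorphism.

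Passing to a subset of $E$ and flowing forward, we may now assume that Lemma 5 applies to every state in $E$, with the same $I$. This $I$ is not transitive, because $(v,0)$ is tangent to $J$.

Choose $\xi_0\in E_0$ and numbers $\alpha_j$ so that the field $(\xi_0+\sum\alpha_jv_j,\,0)$ is transversal to $J$ at a density point of $E$. The translates of $E$ along this field have positive $\mu$-measure. One of them therefore has its factor states in $R_I$.

Such a translation only shifts each factor state along its own orbit. So Lemma 3 applies to a state of $E$, although that state is confined to $I$. This is a contradiction. ∎

By (a), the flow is completely hyperbolic, and (Q3) is available for $Q$.

## 5. The tail bound

A *pencil* at $y$ is a $C^1$ family of regular trajectories $\gamma_s:[0,u]\to\bar Q$, $0\le s<1$. We require that $\gamma_0$ is the orbit of $y$ and that each $Y_s=\partial_s\gamma_s$ is a decreasing Jacobi field. Its width at time $t$ is

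$$\ell(t)=\int_0^1|Y_s(t)|\,ds .$$

This function is nonincreasing. The *width* of the pencil is $\ell(0)$. By (1), when the pencil stays away from the walls and continues for a definite time, its states form a path of length $O(\ell(t))$.

The pencil is a *cut at time $u$* if, as $s\to1$, it converges to a trajectory $\gamma_1$ whose first singular collision occurs at time $u$. Its *terminal state* is $(\gamma_1(u),\dot\gamma_1(u-))$.

**Lemma 7.** *Let $y=(q,v)$ have a regular future and lie in a fixed compact subset of $M$. Let $\delta$ be small.*

(a) *Let $t\ge2$ be a non-collision time, and suppose $y$ has no cut of width at most $\delta$ at a time at most $t$. Then $y$ lies on the graph of a $C^1$ map $V:B(q,\delta/2)\to\mathbb S^{d-1}$ whose orbits all reach the point $q(S^ty)$ regularly.*

(b) *For $y$ outside a fixed null set, if $y$ has no cut of width at most $\delta$, then $W^s(y)$ contains a $C^1$ graph through $y$ over $B(q,\delta/2)$.*

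*In both cases, the tangent spaces of the graph are spanned by the flow direction and decreasing fields. In particular, $|DV|=O(1)$ and $\langle DV\xi,\xi\rangle\le0$.*

*Proof.* In (a), use the immersed manifold obtained by flowing backwards regularly from $q(S^ty)$ in all directions. In (b), use $W^s(y)$. The tangent Jacobi fields vanish at the final time or tend to zero, so they are decreasing by convexity. By (1), the manifold projects to $Q$ by a local diffeomorphism, with bounded inverse derivative near $q$.

It suffices to lift each radius of $B(q,\delta/2)$. A partial lift has a limit at its endpoint. Shift its states by times $O(\delta)$ to make the variation orthogonal to the velocity. This gives a pencil of width at most $\delta$. By hypothesis, the limiting orbit is regular for the required time.

In (a), the lift now extends by the inverse function theorem. In (b), dominated convergence gives $\ell(t)\to0$. At a sufficiently late return of $y$ to a fixed Pesin block, the whole path and its endpoint lie inside the local stable disc. So the lift extends in this case too. ∎

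### Where cuts end

The next lemma shows that cuts cannot concentrate near a null set of singular states. We first describe the boundary more closely.

Let $\Gamma_0\subset\Gamma$ be the union of the contact sets $\bar C\cap\bar C'$ of disjoint open cylinders. Put $\Gamma_1=\overline{\Gamma\setminus\Gamma_0}$. Then $\dim(\Gamma_0\cap\Gamma_1)\le d-3$.

Near a contact point, the two cylinders have the form $\{h<-g(z)\}$ and $\{h>g'(z)\}$. Here $z$ ranges over their common tangent hyperplane, $g\asymp\operatorname{dist}(z,A)^2$, and $g'\asymp\operatorname{dist}(z,A')^2$. This gives:

**(G1)** A point of $\bar Q$ at small distance $r$ from the contact set lies within $O(r^2)$ of the tangent hyperplane. The sum of its distances to $C$ and $C'$ is at least $cr^2$. The part of $Q$ within $r$ of $\Gamma_0$ has volume $O(r^3)$.

We also need:

**(G2)** Let $p\in\partial C\cap\bar Q$ and $p'\in\partial C'\cap\bar Q$ be close, with $C\ne C'$. Suppose that $C\cap C'\ne\emptyset$, or that the segment $pp'$ is tangent to $C$ at $p$. Then $\operatorname{dist}(p,\Gamma)=O(|p-p'|)$.

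To see this, suppose first that the open cylinders intersect. Their normals at a common boundary point are not opposite, so locally both cylinders are subgraphs over one hyperplane. The two graphs are ordered oppositely at $p$ and $p'$, and hence meet in between. If instead the cylinders only touch, tangency gives $\operatorname{dist}(p',C)=O(|p-p'|^2)$, and (G1) applies. The constants are uniform by periodicity and compactness.

Let $\Gamma^*$ consist of the points $p\in(\Gamma\cap\bar Q)\setminus\Gamma_0$ near which $\Gamma$ is an analytic $(d-2)$-manifold contained in the boundary of every cylinder through $p$. It contains almost all of $\Gamma_1\cap\bar Q$.

At $p\in\Gamma^*$, the outward normals $n_i$ of these cylinders lie in one plane, and no two are opposite. They lie in an open half-plane, since otherwise the closed cylinders would cover a neighbourhood of $p$.

Let $\Sigma$ be the disjoint union of two manifolds of dimension $2d-3$:

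- $\Sigma_{\rm tan}$ consists of the pairs $(p,v)$ with $p\in\partial Q\setminus\Gamma$ and $v$ tangent to the wall but not to its generators.
- $\Sigma_{\rm cor}$ consists of the pairs $(p,v)$ with $p\in\Gamma^*$ and $\langle v,n_i\rangle<0$ for all $i$.

**Lemma 8.** *Let $\Sigma'\subset\Sigma$ have full measure, and let $\varepsilon>0$. There is a compact set $K\subset\Sigma'$ with the following property. Let $\mathcal O$ be any neighbourhood of $K$ in $\Sigma$, and let $T\ge1$. For small $\delta$, the states having a cut of width at most $\delta$, at a time in $[T,T+1]$, with terminal state outside $\mathcal O$, form a set of measure at most $\varepsilon\delta$.*

*Proof.* Invariance of $\mu$ gives

$$\mu\{y:\text{the orbit spends time at least }\lambda\text{ in }X\text{ during }[T-1,T+1]\}\le 2\mu(X)/\lambda. \tag{3}$$

Consider a cut at time $u$ with terminal state $(p,v)$. We have $|\gamma_0-\gamma_1|\le\delta$. Put $\rho=\min(1,\operatorname{dist}(p,\Gamma))$. If $\rho>0$, the singular collision is a tangency. By (G2), $\gamma_1$ is then straight on $[u-c\rho,u]$, for a small constant $c$.

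Below, $b_0$ is a large constant depending on the table, and $b$ is a large constant depending also on $\varepsilon$.

**Case 1: $\operatorname{dist}(p,\Gamma_0)\le b_0\sqrt\delta$.** We show that these cuts contribute $o(\delta)$. Fix a small $\eta>0$ and distinguish three situations.

If $\operatorname{dist}(p,\Gamma_0)\le\eta\sqrt\delta$, then $\gamma_0$ spends time $\eta\sqrt\delta$ within $3\eta\sqrt\delta$ of $\Gamma_0$. By (G1) and (3), the contribution is $O(\eta^2\delta)$.

If $\operatorname{dist}(p,\Gamma_1)\le\eta\sqrt\delta$, then $p$ is within $o(1)$ of $\Gamma_0\cap\Gamma_1$. So $\gamma_0$ spends time $\sqrt\delta$ in a region of volume $o(\delta^{3/2})$. The contribution is $o(\delta)$.

Otherwise $\gamma_1$ has a final straight stretch of length $\lambda=c\eta\sqrt\delta$. By (G1), this stretch lies in a slab of thickness $O(\delta)$, so $v$ makes an angle $o(1)$ with the slab. On this stretch,

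$$\int|\dot\gamma_0-v|^2=2\int(1-\langle\dot\gamma_0,v\rangle)\le4\delta .$$

For at least half the stretch, $\dot\gamma_0$ therefore also makes an angle $o(1)$ with the slab. The corresponding states have measure $o(\delta^{3/2})$, and (3) gives $o(\delta)$. Finally, let $\eta\to0$.

**Case 2: Case 1 does not hold, and $\rho\ge b\delta$.** Let $C$ be the cylinder touched at $p$, and put $\lambda=\min(c\rho,\sqrt\delta)$. During $[u-\lambda,u]$, the trajectory $\gamma_0$ stays within $\lambda+\delta$ of $p$ and within $O(\delta)$ of $C$.

It meets no other cylinder in this interval. Cylinders intersecting $C$ are excluded by (G2), for $c$ small and $b$ large. Cylinders touching $C$ are excluded by (G1), for $b_0$ large. By convexity it meets $C$ at most once.

Hence $\gamma_0$ has a straight piece of length at least $\lambda/2$. On this piece its velocity is within $4\delta/\lambda$ of $v$, and its velocity component normal to $C$ is $O(\delta/\lambda)$.

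First suppose $c\rho<\sqrt\delta$ and $\rho\in[R,2R]$. The positions within $O(R)$ of $\Gamma$ and within $O(\delta)$ of a wall have volume $O(R\delta)$; to see this, cover $\Gamma$ by $O(R^{2-d})$ balls of radius $R$. The admissible velocities have measure $O(\delta/R)$. By (3), the contribution is $O(\delta^2/R)$. Summing over $R=2^mb\delta$ gives $O(\delta/b)$. Fix $b$ so that this is less than $\varepsilon\delta/4$.

Now suppose $\lambda=\sqrt\delta$. Choose a compact set $K_{\rm tan}\subset\Sigma'\cap\Sigma_{\rm tan}$. If the terminal state is outside a neighbourhood $\mathcal O$ of it, the states on the straight piece lie over an $o(1)$-neighbourhood of $\overline{\Sigma_{\rm tan}\setminus\mathcal O}$. They have height $O(\delta)$ and normal velocity $O(\sqrt\delta)$. By (3), the contribution is

$$O(\delta)\big(|\Sigma_{\rm tan}\setminus K_{\rm tan}|+o(1)\big).$$

Choose $K_{\rm tan}$ so that this is less than $\varepsilon\delta/4$.

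**Case 3: Case 1 does not hold, and $\rho<b\delta$.** Then $p$ is within $b\delta$ of $\Gamma_1$.

Call $(p',v')\in\Gamma^*\times\mathbb S^{d-1}$ *good* if, for every product $g$ of the reflections at $p'$, the vector $gv'$ is transversal to all walls at $p'$ and $(p',gv')\notin\Sigma_{\rm cor}\setminus\Sigma'$. Almost every pair is good.

For a good pair, start with $v'$ or $-v'$. Repeatedly reflect in any wall whose normal has negative inner product with the current vector. We claim that every such sequence is finite.

Choose $n$ with $\langle n,n_i\rangle>0$ for all $i$. Each step increases the inner product with $n$ by at least a constant times the size of the step. An infinite sequence would therefore converge, and its limit would be orthogonal to all normals used infinitely often. Consecutive normals are independent, so the limit would have zero component in the normal plane. But the length of that component is constant and nonzero. This proves the claim. By König's lemma, the lengths of the sequences are bounded for each good pair.

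Trajectories through states tending to a good pair have successive velocities tending, along a subsequence, to such a sequence. So, as long as they do not hit $\Gamma$, they make boundedly many collisions near $p'$ in either time direction. These collisions are uniformly transversal, and all occur within time $o(1)$.

Choose a compact set $K'$ of good pairs on which the sequences have length at most some $m$, with complement of small measure. Let $K_{\rm cor}$ consist of all $(p',gv')\in\Sigma_{\rm cor}$ with $(p',v')\in K'$ and $g$ a product of at most $m$ reflections. This is a compact subset of $\Sigma'$.

During $[u-\delta,u]$, the trajectory $\gamma_0$ stays within $(b+2)\delta$ of $\Gamma_1$. Let $\mathcal O'$ be any neighbourhood of $K'$. By (3), the cuts for which all these states lie outside $\mathcal O'$ contribute

$$O(b^2\delta)\big(|(\Gamma^*\times\mathbb S^{d-1})\setminus K'|+o(1)\big).$$

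Choose $K'$ so that this is less than $\varepsilon\delta/4$.

It remains to show that the other cuts end in $\mathcal O$ when $\mathcal O'$ and $\delta$ are small. Take a sequence of cuts with $\delta\to0$ for which one of these states tends to $(p',v')\in K'$. Follow $\gamma_0$ backwards. Along a subsequence,

$$\gamma_0(u-t)\to p'-tv''$$

on a fixed short interval of times $t\ge0$, with $(p',v'')\in K_{\rm cor}$. The same holds for $\gamma_1$, which therefore approaches $p'$ with velocity tending to $v''$.

The pair $(p',v'')$ is good, so $\gamma_1$ has no tangency there. Its singular collision is thus in $\Gamma$. It cannot first reflect near $p'$: after reflecting, it would move away from that convex cylinder, whose boundary contains the local part of $\Gamma$. Hence its terminal state tends to $(p',v'')$ in $\Sigma_{\rm cor}$.

Take $K=K_{\rm tan}\cup K_{\rm cor}$. ∎

### Late cuts are rare

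Flowing $\Sigma$ backwards for a short time gives hypersurfaces with $\langle w,\dot w\rangle<0$. Apply Lemma 1 and Proposition 6(b) in reversed time. For almost every point of $\Sigma$, the past is regular and its neutral vectors are tangent to this hypersurface. From now on, $\Sigma'$ denotes this set of full measure.

Let $\mathcal E(\delta,T)$ be the set of states having a cut of width at most $\delta$ at a time in $[T,T+1]$.

**Proposition 9.** *For every $\varepsilon>0$ and every sufficiently large $T$, we have $\mu(\mathcal E(\delta,T))\le\varepsilon\delta$ for all small $\delta$.*

*Proof.* Take $K$ from Lemma 8 with $\varepsilon/2$. Choose $\tau>0$ so that the backward rays from a neighbourhood of $K$ are free for time $3\tau$. These rays form a hypersurface $X$. Let $\psi$ be a local signed distance to $X$, and fix $\eta>0$.

We claim the following when $T$ is large and $\mathcal O$ and $\delta$ are small. For a cut of width at most $\delta$, ending in $\mathcal O$ at a time $u\ge T$,

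$$|d\psi(Y_s)|\le\eta\,|Y_s(0)|\quad\text{at all times }u-t,\quad \tau\le t\le2\tau. \tag{4}$$

If not, take counterexamples with $u\to\infty$, $\delta\to0$ and terminal states converging to a point of $K$. Normalize $|Y_s(0)|=1$ and move time $u-t$ to zero. By (1), a subsequence converges to a Jacobi field $Y$ along the regular past of a state of $X$, with $|d\psi(Y)|\ge\eta$.

The function $|Y|$ is bounded, convex and nonincreasing on $(-\infty,0]$. It is therefore constant, and $Y$ is neutral. This contradicts the definition of $\Sigma'$ and proves (4).

Integrate (4) in $s$. Since $\gamma_1$ lies on $X$, the orbit $\gamma_0$ spends time $\tau$ within $\eta\delta$ of a fixed compact piece of $X$. By (3), such orbits have measure $O(\eta\delta)$, with a constant independent of $\eta$, $T$ and $\mathcal O$. Choose $\eta$ small. Lemma 8 handles the remaining cuts. ∎

We use the following counting inequality. For measurable $D$, any set $E$, and $m\ge0$,

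$$\mu\big\{y\in D:\ \exists n\ge0,\ S^ny\in E,\ \#\{1\le l\le n:S^ly\in D\}=m\big\}\le\mu(E). \tag{5}$$

To prove it, replace $E$ by a measurable hull. The state $y$ is recovered from $S^ny$ as its $(m+1)$-st backward visit to $D$, counting time zero. The images corresponding to different $n$ are therefore disjoint subsets of $E$.

Call an increasing family of sets $D_\delta\subset M$ *thin at $x^\circ$* if, for every $\theta>0$, there is a neighbourhood $U$ of $x^\circ$ such that

$$\mu\{x\in U:\ \mu(D_\delta\cap B(x,\delta))>\theta\,\delta^{\dim M}\}=o(\delta).$$

Thinness is preserved by finite unions, by adding null sets, and by taking preimages under submersions.

**Proposition 10.** *Suppose $x^\circ$ has a regular sufficient future. The sets of states having a cut of width at most $\delta$ are thin at $x^\circ$. Near $x^\circ$, the graphs in Lemma 7(b) satisfy*

$$\langle DV\xi,\xi\rangle\le-c|\xi|^2\qquad(\xi\perp v^\circ).$$

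*Proof.* By sufficiency, (1) and compactness, there are an integer $T_0$ and a number $\chi<1$ such that, near $x^\circ$, every field decreasing on $[0,T_0]$ satisfies

$$|Y(T_0)|\le\chi|Y(0)|.$$

Together with convexity of $|Y|$, this proves the last assertion.

Any two fields decreasing on $[0,\infty)$ have $\omega=0$, because they are bounded and their derivatives are square integrable. As a neighbourhood $U$ of $x^\circ$ shrinks, the first singular times of its states tend uniformly to infinity.

Given $\theta'>0$, compactness and Lemma 1 therefore let us choose $U$ so that the following holds. For every sufficiently narrow cut starting in $U$ and ending in $\Sigma$, the initial vectors $(Y_s,\dot Y_s)$ make angle at most $\theta'$ with the singular hypersurface through the initial state of $\gamma_1$. We may also assume that all these cuts occur after time 1.

Fix $U$. Given $\varepsilon$, take $T$ from Proposition 9.

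*Cuts at times $u\ge T$.* Put $n=\lfloor u-T\rfloor$, and suppose the orbit of $y\in U$ visits $U$ at $m$ of the times $1,\dots,n$. At least $m/T_0-1$ of these visits start disjoint intervals of length $T_0$ inside $[0,n]$. Hence

$$S^ny\in\mathcal E(\chi^{m/T_0-1}\delta,\,T).$$

Sum (5) over $m$. These states have measure $O(\varepsilon\delta)$.

*Cuts at times $u\le T$.* Apply Lemma 8 with $\varepsilon/T$. After discarding measure $\varepsilon\delta$, the terminal states lie in a compact subset of $\Sigma$ whose pasts are regular for time $T+1$.

Flowing backwards from the first singular collision is an injective immersion. So the initial states of the trajectories $\gamma_1$ lie in a compact subset of an embedded hypersurface. In each ball of radius $O(\delta)$, this subset is within $o(\delta)$ of one hyperplane. By the angle bound, the states $y$ in question lie within $O(\theta'\delta)$ of that hyperplane. They occupy a proportion $O(\theta')$ of each $\delta$-ball.

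Choose $\theta'$ small in terms of $\theta$. By Fubini's theorem and Markov's inequality, the remaining states, of measure $O(\varepsilon\delta)$, can violate the density bound only for a set of centres of measure $O(\varepsilon\delta/\theta)$. Since $\varepsilon$ is arbitrary, thinness follows on a slightly smaller neighbourhood. ∎

## 6. Ergodicity

Let $f$ be the indicator function of an invariant set. Let $\mathcal B$ be the set of states having no neighbourhood on which $f$ is almost everywhere constant. This set is closed in $M$ and invariant along regular segments. Choose the version of $f$ that is locally constant outside $\mathcal B$.

**Lemma 11.** *Let $(D_\delta)$ be thin at $x^\circ=(q^\circ,v^\circ)$. Let $F\subset(v^\circ)^\perp$ be a subspace, and let $\pi$ be a smooth $F$-valued map near $v^\circ$ with $D\pi(v^\circ)=P_F$.*

*Suppose every $x=(q,v)\notin D_\delta$ near $x^\circ$ lies on the graphs of two $C^1$ maps $V_x^\pm:B(q,\delta/2)\to\mathbb S^{d-1}$ satisfying, uniformly,*

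$$|DV_x^\pm|=O(1),\qquad \langle DV_x^+\xi,\xi\rangle\le-c|\xi|^2,\qquad\langle DV_x^-\xi,\xi\rangle\ge0\qquad(\xi\in F).$$

*Suppose also that $f(x)=f(y)$ whenever $\pi V_x^+(a)=\pi V_y^-(a)$ for some $a$. Then $x^\circ\notin\mathcal B$.*

*Proof.* Let $x,y\notin D_\delta$ be near $x^\circ$, with $|x-y|\le c'\delta$. For $\xi\in F$ with $|\xi|\le\delta/4$, put

$$g(\xi)=\pi V_y^-(q+\xi)-\pi V_x^+(q+\xi).$$

Then $|g(0)|=O(c'\delta)$ and $\langle Dg\,\zeta,\zeta\rangle\ge c|\zeta|^2/2$ for $\zeta\in F$. For a small fixed $c'$, the field $g$ points outwards on the boundary sphere, so it has a zero. Thus $f(x)=f(y)$.

In local coordinates, take a grid of cubes of diameter $c'\delta/2$. Call a cube good if $D_\delta$ occupies less than half of it. By thinness, the other cubes have total volume $o(\delta)$ in some fixed ball about $x^\circ$.

On a good cube, let $f_\delta$ be the common value of $f$ outside $D_\delta$. On the other cubes put $f_\delta=0$. Adjacent good cubes have the same value, so the total variation of $f_\delta$ is $o(1)$. On good cubes $f_\delta$ is the majority value of $f$, so $f_\delta\to f$ in $L^1$. Hence the distributional gradient of $f$ vanishes in the ball. ∎

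### Step 1. A state with regular sufficient past and regular sufficient future is not in $\mathcal B$.

Apply Lemma 11 with $F=(v^\circ)^\perp$ and $\pi=P_F$. Use the stable and unstable graphs supplied by Lemma 7(b) and Proposition 10. Their intersections are transversal, so (2) gives the last hypothesis.

Call a hypersurface a *sheet* if it is a relatively open subset of $\mathcal B$. Regular images of sheets are sheets.

### Step 2. On every sheet, $\langle w,\dot w\rangle=0$.

Otherwise, reversing time if necessary, there is a sheet $J$ on which $\langle w,\dot w\rangle>0$. By Lemma 1 and Proposition 6(b), choose $x^\circ\in J$ with regular future and with $N^+(x^\circ)\times\{0\}$ tangent to $J$. Choose $T_0$ so that the collisions before time $T_0$ determine $N^+(x^\circ)$.

Let $\psi$ be a defining function for $J$, with $d\psi=\omega(w,\cdot)$ at $x^\circ$. For a small ball $U$ about $x^\circ$, put

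$$D=\{y\in U:\delta\le\psi(y)\le2\delta\}.$$

Then $\mu(D)\asymp\delta$. We shall show that $\mu(D)=o(\delta)$.

Consider a graph as in Lemma 7, and move its base point in the direction $w$. The derivative of $\psi$ is close to

$$\langle w,DVw\rangle-\langle\dot w,w\rangle\le-\langle\dot w,w\rangle<0.$$

There is therefore a constant $b$, unaffected by shrinking $U$, such that every such graph of radius $b\delta/2$ through a state of $D$ meets $J$.

For $y\in D$ with regular future, let $u(y)$ be the infimum of the times of its cuts of width at most $b\delta$. For every non-collision time $t$ with $2\le t<u(y)$, Lemma 7(a) gives a pencil on $[0,t]$ of width at most $b\delta$. This pencil joins the orbit of $y$ to a regular segment in $\mathcal B$.

At $x^\circ$, a decreasing field with $|Y(T_0)|=|Y(0)|$ is neutral, and so has $d\psi(Y)=0$. By compactness, after shrinking $U$, every field decreasing on $[0,T_0]$ at a state near $\bar U$ satisfies

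$$|Y(0)|-|Y(T_0)|\ge c\Big(|d\psi(Y)|-\frac{|Y(0)|}{2b}\Big). \tag{6}$$

Suppose $S^ny\in D$ and $n+T_0\le t$. At time $n$, the other end of the pencil is a nearby state of $\mathcal B$, and so lies on $J$. Therefore $\int|d\psi(Y_s)|\,ds\ge\delta$ at that time. Integrating (6) gives

$$\ell(n)-\ell(n+T_0)\ge c\delta/2 .$$

The initial width is at most $b\delta$. So the number of integer return times to $D$ before $u(y)-T_0$ is at most a constant $m_0$, independent of $y$ and $\delta$. By Poincaré recurrence, $u(y)<\infty$ almost everywhere on $D$. Choose a cut of width at most $b\delta$ at a time $u<u(y)+1$.

Given $\varepsilon$, take $T\ge T_0+2$ as in Proposition 9. Apply (5) with $n=\lfloor u-T\rfloor$. The states with $u\ge T$ have measure at most $(m_0+1)\varepsilon b\delta$.

The states with $u<T$ lie within $O(\delta)$ of both $J$ and the closed set of states that are singular by time $T$. By Lemma 1, this closed set meets $J$ in a null subset of $J$. These states therefore have measure $o(\delta)$.

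Since $\varepsilon$ is arbitrary, $\mu(D)=o(\delta)$, a contradiction.

### Step 3. Every sheet lies in $Q\times H$.

Differentiating $\langle w,\dot w\rangle=0$ along the flow gives $\dot w=0$. Thus a sheet is locally $J=B\times Z^\circ$, where $B$ is a ball in $Q$ and $Z^\circ\subset\mathbb S^{d-1}$ has codimension one and normal $w$. Let $Z$ be the Zariski closure of $Z^\circ$, and put

$$I=\{i:G_iZ=Z\}.$$

By (Q2), $I$ is not transitive.

Suppose a piece of $J$ passes through a regular collision of type $i$. Its image is a sheet, so $\dot w=0$ after the collision as well. Hence $P_iw\in\mathbb RP_iv$ throughout this piece, and Lemma 4(a) gives $i\in I$. The new velocity manifold lies in $G_iZ=Z$ and has the same dimension, so its Zariski closure is again $Z$.

By induction, every state of $J$ with regular future is confined to $I$. By Lemma 1, this includes almost every state of $J$.

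The sets $\{v_j=0\}$, $j\ge1$, have codimension at least 2 in the sphere. Outside them, Lemma 4(b) shows that $J\to\prod M_j$ is a submersion. So almost every state of $J$ has its factor states in $R_I$. Lemma 3 forces $v\in H$ almost everywhere on $J$, and hence everywhere on $J$.

### Step 4. We have $\mathcal B\subset Q\times H$.

Suppose the locally compact set $\mathcal B'=\mathcal B\setminus(Q\times H)$ is nonempty.

We first show that no nonempty relatively open subset of $\mathcal B'$ lies in a closed semialgebraic set with empty interior. If one did, stratify that set, and choose a point of the subset in a stratum of largest possible dimension. Near this point, $\mathcal B$ is contained in the stratum. Its complement in a small ball must be disconnected, since otherwise $f$ would be almost everywhere constant there. So the stratum has codimension one, and $\mathcal B$ locally fills it. This gives a sheet, contrary to Step 3.

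Consequently, the states whose past and future are both generic are residual in $\mathcal B'$. Divide them into countably many classes according to:

- the sets $I^+$ and $I^-$ of types occurring infinitely often in the future and in the past;
- an integer $n$ such that only $I^+$ occurs after time $n$ and only $I^-$ occurs before time $-n$.

By Baire's theorem, one class is dense in a nonempty relatively open subset of $\mathcal B'$. Choose $x^\circ$ in this class and this subset.

If $I^+$ or $I^-$ is transitive, Lemma 5 gives a state on the orbit of $x^\circ$ whose past and future are both sufficient. This contradicts Step 1. So neither is transitive.

Choose non-collision times $t_+>n$ and $t_-<-n$, and put $x^\pm=S^{t_\pm}x^\circ$. Near $x^+$, every state of $\mathcal B$ is a limit of states confined to $I^+$. The corresponding statement holds for the past near $x^-$. The velocities of $x^\pm$ lie outside $H$.

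We now apply Lemma 11 at $x^+=(q^+,v^+)$.

*The graphs $V^+$.* Use the splitting for $I^+$. By Lemma 5, each factor state $x_j^+$ has a regular sufficient future in $M_j$. Apply Lemma 7(b) and Proposition 10 in these factors. For $x=(q,v)$ outside a thin family, we obtain stable graphs $V_{x_j}$. Put

$$V_x^+(a)=v_0+\sum_{j\ge1}|v_j|\,V_{x_j}(a_j).$$

These maps satisfy the bounds of Lemma 11 with $F=N_{I^+}(v^+)^\perp$.

After discarding a null set, assume $(x_j)\in R_{I^+}$. By Lemma 3, the set $\mathcal B$ then contains no state $(a,v')$ near $x^+$ for which

$$v'_j/|v'_j|=V_{x_j}(a_j)\qquad(1\le j\le p). \tag{7}$$

This holds for all nearby speeds $|v_j'|$ and all nearby $v'_0$. In particular, the graph of $V_x^+$ avoids $\mathcal B$.

*The graphs $V^-$.* The same construction in reversed time gives graphs near $x^-$ that avoid $\mathcal B$. They are tangent to the flow, and their Jacobi fields satisfy $\langle Y,\dot Y\rangle\ge0$.

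Transport them by the local diffeomorphism $S^{t_+-t_-}$. The inequality persists and $|Y|$ does not decrease. The induced map on positions therefore does not shorten tangent vectors, so the images contain graphs $V_y^-$ over balls of the same radius. These graphs have bounded derivative, satisfy $\langle DV_y^-\xi,\xi\rangle\ge0$, and avoid $\mathcal B$. They exist outside a family that is thin at $x^+$.

*Joining the graphs.* Put

$$\pi(v)=\sum_{j\ge1}|v_j^+|\,P_F(v_j/|v_j|).$$

Then $D\pi(v^+)=P_F$. Near $v^+$, two velocities have the same image under $\pi$ exactly when all their directions $v_j/|v_j|$ agree.

Suppose $\pi V_x^+(a)=\pi V_y^-(a)$. The short great-circle arc between these two velocities then satisfies (7). Follow the first graph from $x$, then this arc, then the second graph to $y$. This path avoids $\mathcal B$, so $f(x)=f(y)$.

Lemma 11 gives $x^+\notin\mathcal B$, a contradiction.

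### Step 5. The function $f$ is constant.

Since $Q$ is connected, Step 4 shows that $f$ depends only on $v$, almost everywhere.

At a wall of type $i$, the normals fill an open subset of the unit sphere of $L_i$. By invariance, the closed subgroup of $O(d)$ fixing $f\in L^2(\mathbb S^{d-1})$ contains the reflections with these normals. Their products include all small rotations in the planes of $L_i$ containing one fixed normal. These rotations generate $G_i$. By (Q2), $f$ is constant.

Thus the flow is ergodic. It is completely hyperbolic by Proposition 6(a), and Bernoulli by (Q4). This completes the induction and proves the Theorem. ∎

## 7. Hard balls

We use the kinetic metric $\sum m_i|dq_i|^2$.

**Proof of Corollary B.** The reduced system is a cylindric billiard whose velocity space is the space of zero total momentum [S2, §2.4]. Unequal radii change only the radii of the cylinders. The base space $L_{ij}$ consists of the vectors with

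$$\xi_i=a/m_i,\qquad \xi_j=-a/m_j,\qquad a\in\mathbb R^\nu,$$

and all other entries zero.

The collision graph of any component $Q$ is connected. Otherwise, translating one class of balls relative to the rest would preserve every wall, and hence preserve $Q$. But some such translation makes two centres coincide.

The spaces $L_{ij}$ along the edges of a connected graph span the zero-momentum space. Edges with a common vertex give non-orthogonal spaces. So $Q$ is transitive, and the Theorem applies. ∎

**Proof of Corollary A.** We unfold the box, a device also used in [S1]. The centres move in $\Pi=\prod_\alpha[0,l_\alpha]$. Folding maps the torus $\prod_\alpha\mathbb R/2l_\alpha\mathbb Z$ onto $\Pi$. The distance between the folded images of $q_i$ and $q_j$ is

$$\min_g\operatorname{dist}(q_i,gq_j),$$

where $g$ ranges over the diagonal matrices with entries $\pm1$.

If the balls have radius $r$, the unfolded system is therefore the billiard outside the round cylinders

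$$C_{ij,g}=\{\operatorname{dist}(q_i,gq_j)<2r\}.$$

Their base spaces $L_{ij,g}$ consist of the vectors with $\xi_i=a/m_i$, $\xi_j=-ga/m_j$, and other entries zero.

Let $Q$ be the unfolded component containing the given component of the box system. Folding makes the box flow a factor of the flow in $Q$. By Ornstein's theorem, factors of Bernoulli flows are Bernoulli. So it suffices to show that $Q$ is transitive.

For each edge $ij$ of the collision graph, $C_{ij,\mathrm{id}}$ is a wall. As above, these base spaces span the zero-momentum space and have a connected non-orthogonality graph.

Fix a coordinate $\alpha$. Translate all balls until some centre $q_i$ reaches the face $q_{i,\alpha}=0$. This configuration lies in $Q$ and is fixed by the reflection $q_{i,\alpha}\mapsto-q_{i,\alpha}$. That reflection permutes the components of the unfolded space, so it preserves $Q$.

Let $j$ be a neighbour of $i$ in the collision graph. It follows that $C_{ij,g}$ is a wall, where $g$ reverses only coordinate $\alpha$. Since $\nu\ge2$, the spaces $L_{ij,g}$ and $L_{ij,\mathrm{id}}$ intersect nontrivially. Moreover, $L_{ij,g}$ contains a vector with total momentum $2e_\alpha$.

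Doing this for every $\alpha$ gives walls whose base spaces span $\mathbb R^{\nu N}$ and have a connected non-orthogonality graph. Hence $Q$ is transitive.

Finally, suppose the whole configuration space is connected. Its collision graph has an edge, because $Q$ has a wall. The graph is invariant under all permutations of the balls, because their radii are equal. It is therefore complete. ∎

Connectedness of the collision graph cannot be dropped from Corollary A, since each component of the graph conserves its own kinetic energy.
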